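\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bA}{\mathbf A}
\newcommand{\bM}{\mathbf M}
\newcommand{\be}{\mathbf e}

\title[Singular set of Brakke flows of curves]{Countability of the singular set for time slices of Brakke flows of curves}
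\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, outside a set of times of Hausdorff dimension at most $1/2$, an integral Brakke flow of curves has no branch points and is smooth away from a closed countable set of junctions. Multiplicity and codimension are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In his monograph \cite{Bra}, Brakke proved that almost every time slice of a weak mean curvature flow of unit density is smooth away from a closed null set. His argument does not apply where several sheets are tangent. By analogy with stationary varifolds, one expects the singular set of a typical slice to have codimension one, whatever the multiplicity. Here we prove this for flows of curves, and we identify the singular points.

Let $U\subset\R^{1+n}$ be open and let $I$ be an open interval. An \emph{integral Brakke flow of curves} is a family of Radon measures $(\mu_t)_{t\in I}$ on $U$, with locally uniformly bounded mass, having the following properties. For a.e.\ $t$, $\mu_t$ is the weight of an integral $1$-varifold with multiplicity $\theta$, unit tangent $\xi$ and curvature $H$, that is
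\begin{equation}\label{F}
\int(\xi\cdot D_\xi Y+Y\cdot H)\,d\mu_t=0\qquad\forall Y\in C^1_c(U,\R^{1+n}).
\end{equation}
Moreover $H\in L^2_{\rm loc}(d\mu_t\,dt)$, and for all $t_1<t_2$ and $0\le\Phi\in C^1_c(U\times I)$,
\[
\Big[\int\Phi\,d\mu_t\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(\Phi_t+\nabla\Phi\cdot H-\Phi|H|^2)\,d\mu_t\,dt .
\]

\begin{definition}
A point of $\spt\mu_t$ is \emph{regular} if, in some neighborhood of it, $\mu_t$ is a constant integer multiple of the length measure of a $C^\infty$ embedded curve. The remaining points of $\spt\mu_t$ form the relatively closed set $\Sing(\mu_t)$.
\end{definition}

\begin{theorem}[Structure of the singular set]\label{thm:main}
Let $(\mu_t)_{t\in I}$ be an integral Brakke flow of curves. There is a set $E\subset I$ with $\dim_{\cH}E\le\frac12$ such that, for every $t\in I\setminus E$:
\begin{enumerate}
\item $\mu_t$ has a unique tangent cone at each point of its support, and this cone is a stationary union of finitely many half-lines with integer multiplicities;
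\item a point is regular if and only if its tangent cone is a line, of any multiplicity;
\item $\Sing(\mu_t)$ is countable.
\end{enumerate}
\end{theorem}

The static triple junction shows that the resulting bound $\dim\Sing(\mu_t)=0$ is optimal. No bound of this kind follows from information on a single slice, since two smooth curves can be tangent along a Cantor set of positive length.

Brakke's theorem was reproved and extended by Kasai and Tonegawa \cite{KaT}. Regularity near triple junctions of multiplicity one is due to Tonegawa--Wickramasekera \cite{TW} and Stuvard--Tonegawa \cite{ST}. For arbitrary multiplicity, Liu and Workman \cite{LW} established the parabolic rectifiability of the support. We know of no published bound on the dimension of $\Sing(\mu_t)$ for general integral flows.

In the time-independent case, Allard and Almgren \cite{AA} described stationary $1$-varifolds. Hirsch and Spolaor \cite{HS} proved the codimension one bound for stationary $2$-valued Lipschitz graphs, and their result was refined in \cite{KMW}. The bound for all stationary integral varifolds was obtained in \cite{OA1,OA2}.

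The closest earlier work on curves is that of Kim and Tonegawa \cite{KT}. For the planar flows produced by their construction they show that, at a.e.\ time, the support consists locally of finitely many embedded $W^{2,2}$ curves meeting at angles of $0$, $60$ or $120$ degrees. They expect that a flow made of smooth curves should exist. Since a stationary cone supported in a line has constant multiplicity, Theorem \ref{thm:main} gives the following.

\begin{corollary}
At almost every time, the curves in \cite[Theorems 2.2 and 2.3]{KT} are $C^\infty$ away from their endpoints, and there is no singular point at which all incident curves are tangent to one line.
\end{corollary}

\subsection{Strategy and main new contributions}
We take from \cite{HS} the idea that Almgren's program \cite{Alm,DS} can be run without minimality, using two substitutes. The first is a reverse H\"older inequality, obtained by inserting a height bound in the outer variation; it makes the linearization errors superlinear. The second is to work only with identities that are linear in the quadratic quantities, so that blow-ups can be taken as measures and no strong convergence is needed.

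For curves, the reverse H\"older inequality holds for every multiplicity and without graphicality (Lemma \ref{lem:slice}). Together with the dissipation, it yields five identities for the height, the tilt and the curvature relative to a moving curve, with superlinear errors. The mass dropped in Brakke's inequality enters with a favorable sign. We then divide the points with a tangent line into two classes.

At a point where smooth flows approximate $\mu_t$ to infinite order, we build a center manifold and prove that the slice is smooth. The center manifold is glued from exact solutions that agree to second order, a scheme also used in the elliptic works \cite{BDF,OA1}. The specifically parabolic difficulty is that local backward uniqueness is false. We overcome it by alternating a Carleman estimate on a heat ball with a forward estimate, along a sequence of heat balls whose widths stay bounded below.

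At the other points we prove that a discrete frequency converges to a limit larger than one. A blow-up at two such points at once shows that there are only countably many of them \emph{in space-time}.

The frequency and the Gaussian weights go back to Poon \cite{Poo}; see also \cite{EFV}. Carleman estimates were derived from variational identities in \cite{HaS}. Our relative energy is in the spirit of \cite{FHLS}, and the count of crossings in Section \ref{ss:cones} is in the spirit of \cite{AA}.

\subsection{About the statement}
\begin{remark}[Slices and space-time]
Regularity in Theorem \ref{thm:main} refers to the slice, and this is unavoidable. In Appendix \ref{app} we give a flow for which the points without a smooth space-time neighborhood have positive measure.
\end{remark}

\begin{remark}[What is not proved]
We do not show that the junctions are locally finite, and we do not claim that $\frac12$ is optimal. Dimension one is essential in Sections \ref{ss:high} and \ref{ss:cones}.
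\end{remark}

\subsection{Organization of the paper}
Section \ref{ss:id} derives the identities and Section \ref{ss:high} estimates their errors. Section \ref{ss:cones} treats tangent cones. Sections \ref{ss:uc} and \ref{ss:fin} deal with points of infinite and finite order, and the latter concludes the proof.

\subsection{Notation and standard facts}
We write $X=(x,z)\in\R\times\R^n$ and $Z=(x,t)$. We set $|Z|=\max\{|x|,|t|^{1/2}\}$ and let $P_r(Z)$ be the corresponding open ball. In orders of derivatives and in $C^k$ norms, $\partial_t$ counts twice. The symbol $\iint$ denotes integration against $d\mu_t\,dt$, and $[\,\cdot\,]$ the increment between two times.

After changing countably many slices, which we put in $E$, we may assume that $t\mapsto\mu_t$ is right continuous. Then there is a Radon measure $\nu\ge0$ with
\begin{equation}\label{B}
\Big[\int\Phi\,d\mu_t\Big]=\iint(\Phi_t+\nabla\Phi\cdot H-\Phi|H|^2)-\int\Phi\,d\nu
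\end{equation}
on every interval $(t_1,t_2]$, for $\Phi$ of any sign. Let $\cM$ be the support of $d\mu_t\,dt$. By \cite[5.8]{Bra}, $H\perp\xi$ a.e. Put $\tau=t_0-t$, and
\[
\varrho=(4\pi\tau)^{-1/2}e^{-|X-X_0|^2/4\tau},\quad S=H+\frac{(X-X_0)^\perp}{2\tau},\quad\Box\Psi=\Psi_t-D^2\Psi(\xi,\xi).
\]
For $\Psi$ compactly supported in space, \eqref{F} and \eqref{B} give Huisken's formula
\begin{equation}\label{Hui}
\Big[\int\Psi\varrho\,d\mu_t\Big]=\iint\varrho\,(\Box\Psi-\Psi|S|^2)-\int\Psi\varrho\,d\nu .
\end{equation}
We use its usual consequences \cite{Eck,Ilm,Ton,Whi}. Density ratios are locally bounded. The Gaussian density $\Theta$ is at least $1$ on $\cM$, and it is upper semicontinuous, also along converging flows. Tangent flows exist, are integral, and are self-similar for negative times.

A \emph{solution} is a classical $\R^n$-valued solution of the graphical flow
\begin{equation}\label{CSF}
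u_t=u_{xx}/(1+|u_x|^2).
\end{equation}
We need two facts from linear parabolic theory \cite{LSU}.
\begin{itemize}
\item[(P1)] Solutions bounded in $C^{2,\alpha}$ satisfy interior bounds of every order. The difference of two of them solves a linear system with scalar principal part and smooth coefficients. Hence its interior $C^k$ norms are controlled by the supremum in time of its norm in $(C^3_c)^*$.
\item[(P2)] If $u$ is bounded in $C^6$ and satisfies \eqref{CSF} up to an error of $C^2$ norm $b\ll1$, then in any smaller cylinder there is a solution at $C^{2,\alpha}$ distance $O(b)$ from $u$. To see this, cut off the error and solve for the correction by contraction, with zero initial and boundary data.
\end{itemize}

\section{Variational identities along a moving curve}\label{ss:id}

Let $u(x,t)$ satisfy $|u_x|\le1$, and let its derivatives of order $2,\dots,6$ be bounded by $\Lambda$. Constants in this section may depend on an upper bound for $\Lambda$. Parametrize the graph of $u$ by arclength as $\gamma(s,t)$, and write
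\[
T=\gamma_s,\qquad\kappa=\gamma_{ss},\qquad\gamma_t=W-vT,\qquad W=\kappa+f\perp T .
\]
We call $f$ the \emph{defect}; it vanishes exactly when $u$ is a solution. We normalize $s$ so that $v(0,t)=0$ and $\gamma(0,0)$ lies over $x=0$. Then $v_s=-\kappa\cdot W$. We set $\dot\zeta=\zeta_t+v\zeta_s$.

Suppose that the support of the flow is so close to the graph that its points can be written as $X=\gamma(s,t)+y$, with $y\perp T$, $|y|\le1$ and $|\kappa\cdot y|\le\frac14$. We regard $s$ and $y$ as functions of $(X,t)$. Orient $\xi$ so that $c:=\xi\cdot T\ge0$, and put
\[
p=\xi-cT,\qquad g=1-\kappa\cdot y,\qquad k=\kappa/g,\qquad V=H-k .
\]
By the area formula, $s_\sharp(\frac cg\mu_t)=q\,ds$, where the integer $q(s,t)$ counts the crossings of the normal space with multiplicity. Given a positive integer $Q$, define the \emph{excess} by
\[
\be_t(\zeta)=\int\frac\zeta g\,d\mu_t-Q\int\zeta\,ds=\int\zeta\,\frac{1-c}g\,d\mu_t+\int\zeta\,(q-Q)\,ds .
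\]
The first expression is defined for every $t$. Let $\cE$ be the sum of $|q-Q|\,ds\,dt$ and of the image under $(s,t)$ of the measure
\[
\Big(|p|^2(|p|+|V|)+|y|(|y|^2+|p|^2+|V|^2)+(|f|+|f_s|)(|y|+|p|)\Big)d\mu_t\,dt+|y|\,\nu .
\]

\begin{proposition}[Linearized identities]\label{prop:id}
Let $\zeta(s,t)$ be compactly supported in $s$, and in \eqref{E5} also in $t$. Then
\begin{gather}
\Big[\int\zeta|y|^2d\mu_t\Big]\simeq\iint\dot\zeta|y|^2+2\zeta\,y\cdot V,\label{E1}\\
\iint\zeta_s|y|^2+2\zeta\,y\cdot p\simeq0,\label{E2}\\
\iint\zeta_s\,y\cdot p+\zeta|p|^2+\zeta\,y\cdot V\simeq0,\label{E3}\\
\iint\zeta_s|p|^2+2\zeta\,p\cdot V\simeq0,\label{E4}\\
\iint\tfrac12\dot\zeta|p|^2-\zeta_s\,p\cdot V-\zeta|V|^2\simeq\int\zeta\,d\nu .\label{E5}
\end{gather}
Here $\simeq$ allows an error $C\int(|\zeta|+|\zeta_s|)\,d\cE$. In addition, it allows a \emph{lower order error} $C\Lambda\iint|\zeta||y|^2$ in \eqref{E1}, and in \eqref{E5} a lower order error $C\Lambda\iint|\zeta|(|y|^2+|p|^2)$ and an error $C\int|\dot\zeta|\,d\cE$.
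\end{proposition}

Combining \eqref{E1}, \eqref{E3} and \eqref{E2}, the last one with $\zeta_s$ in place of $\zeta$, we get
\begin{equation}\label{Hh}
\Big[\int\zeta|y|^2d\mu_t\Big]\simeq\iint(\dot\zeta+\zeta_{ss})|y|^2-2\zeta|p|^2 .
\end{equation}

\subsection{Preliminary formulas}
Differentiating $(X-\gamma)\cdot T=0$ gives
\begin{gather*}
\nabla s=T/g,\qquad s_t=v+y\cdot W_s/g,\qquad D_\xi y=p-c(k\cdot y)T,\\
\nabla(\kappa\cdot y)=\kappa+(\kappa_s\cdot y)T/g,\qquad(\partial_ty)^{\perp T}=-W .
\end{gather*}
Since $H\perp\xi$, we have $|T\cdot H|\le|p||H|$ and $cT\cdot H=-p\cdot H$. Also $1-c\le|p|^2$. Hence
\[
J:=c\,k\cdot p+T\cdot H=-p\cdot V+(1-c)(T\cdot H-k\cdot p)=-p\cdot V+O\big(|p|^3(1+|V|)\big).
\]
Testing \eqref{F} with $wT$, for a function $w(X)$, and with $\zeta y$, we obtain for a.e.\ $t$
\begin{gather}
\int(c\,D_\xi w+wJ)\,d\mu_t=0,\label{inner}\\
\int\Big(\zeta_s\frac cg\,y\cdot p+\zeta|p|^2(1+k\cdot y)+\zeta\,y\cdot V\Big)d\mu_t=0 .\label{outer}
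\end{gather}
Finally $\Box|y|^2=-2|p|^2(1+k\cdot y)+2(\kappa\cdot y)^2/g-2y\cdot f$. So for any cutoff $\eta$,
\begin{equation}\label{sub}
\Box(\eta^2|y|^2)\le-\eta^2|p|^2+C(\eta^2+|\nabla\eta|^2+|\eta\,\Box\eta|)|y|^2+\eta^2|f|^2 .
\end{equation}
Suppose $f=0$, and use \eqref{Hui} with $\Psi=e^{-Ct}\eta^2|y|^2$. At any $(X_0,t_0)\in\cM$ near which $\eta=1$ we get, for $t_0-1\le t_1<t_0$, the \emph{mean value inequality}
\begin{equation}\label{mv}
|y(X_0,t_0)|^2\le C\int\eta^2|y|^2\varrho\,d\mu_{t_1}+C\|\eta\|_{C^2}^2\int_{t_1}^{t_0}\!\!\int_{\spt D\eta}|y|^2\varrho\,d\mu_t\,dt .
\end{equation}
With a cutoff in time, it bounds $\sup|y|^2$ by the average of $|y|^2$ on a larger cylinder.

\subsection{The energy identity: proof of Proposition \ref{prop:id}}
We first claim that
\begin{equation}\label{energy}
[\be_t(\zeta)]=\int\be_t\big(\zeta_t+(v\zeta)_s\big)\,dt+\iint\Big(\frac{\zeta_sJ}{g^2}-\frac{\zeta|V|^2}g\Big)-\int\frac\zeta g\,d\nu+\mathcal R,
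\end{equation}
where
\[
|\mathcal R|\le C\iint|\zeta|\big(\Lambda|y|^2+\Lambda|p|^2+|p||f_s|\big)+(|\zeta|+|\zeta_s|)|y||p|(|p|+|V|).
\]
Use \eqref{B} with $\Phi=\zeta/g$. If $F_s=\zeta$, then $\nabla(F(s,t))=\Phi T$, and therefore
\[
\Phi_t=T\cdot\nabla(F_t+\zeta s_t)=\frac{\zeta_t+(v\zeta)_s}g+T\cdot\nabla w,\qquad w:=\frac{\zeta\,y\cdot W_s}g .
\]
The first summand produces the first term in \eqref{energy}, together with $Q[\int\zeta\,ds]$. For the second, \eqref{inner} gives
\[
\int T\cdot\nabla w\,d\mu_t=\int\big(|p|^2\,T\cdot\nabla w-c\,p\cdot\nabla w-wJ\big)d\mu_t=-\int\zeta\,p\cdot W_s\,d\mu_t+\dots,
\]
where the dots stand for terms allowed in $\mathcal R$. Next,
\[
\nabla\Phi\cdot H-\Phi|H|^2=\frac{\zeta_s\,T\cdot H}{g^2}-\frac\zeta g\big(|V|^2+k\cdot V\big)+\frac{\zeta(\kappa_s\cdot y)\,T\cdot H}{g^3},
\]
and the last term is allowed in $\mathcal R$. Test \eqref{F} with $\zeta\kappa/g^2$ and use $\kappa_s\cdot\xi=\kappa_s\cdot p-c|\kappa|^2$. This yields
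\[
-\int\frac\zeta g\,k\cdot V\,d\mu_t=\int\Big(\frac{\zeta_s\,c\,k\cdot p}{g^2}+\zeta\,p\cdot\kappa_s\Big)d\mu_t+\dots .
\]
Since $W_s-\kappa_s=f_s$, adding these formulas proves \eqref{energy}.

Both $(1-c)/g$ and $c(1-c)/g$ equal $\frac12|p|^2+O(|p|^4+|y||p|^2)$. Thus \eqref{energy} gives \eqref{E5}. Formula \eqref{inner} with $w=\zeta$ gives \eqref{E4}, because
\[
\int\zeta_s\frac{c^2}g\,d\mu_t=\int\zeta_s(q-Q)\,ds-\int\zeta_s\frac{c(1-c)}g\,d\mu_t .
\]
Formula \eqref{inner} with $w=\zeta|y|^2$ gives \eqref{E2}, and \eqref{outer} gives \eqref{E3}. Finally, for $\Phi=\zeta|y|^2$ the integrand in \eqref{B} equals
\[
\dot\zeta|y|^2+2\zeta\Big(y\cdot V+\frac{(\kappa\cdot y)^2}g-y\cdot f\Big)+\frac{\zeta_s|y|^2}g(y\cdot W_s+T\cdot H)-\zeta|y|^2|H|^2,
\]
which gives \eqref{E1}.\qed

\section{Higher integrability and approximation by smooth flows}\label{ss:high}

We fix constants $1\gg\delta_0\gg\eps_0\gg a_0$, chosen in this order and depending only on $Q$ and $n$. Write $\xi=(\xi_1,\xi')$. A time $t$ is \emph{graphical} over an interval if, in the slab above that interval, $\mu_t$ is integral, $\int|H|\,d\mu_t\le\delta_0$, $|\xi'|\le\delta_0$ a.e., and almost every hyperplane $\{x=\text{const}\}$ is crossed $Q$ times, counting multiplicity. This property passes to subintervals.

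\begin{definition}
Consider a flow in the slab above $P_r(x_0,t_0)$. It has \emph{multiplicity $Q$} there if its mass is at most $3Qr$ at all times, and at least $99\%$ of the times are graphical over $(x_0-r,x_0+r)$.

A function $u$ is a \emph{reference} in this cylinder if $r^{|\beta|-1}|\partial^\beta u|\le\eps_0$ for $1\le|\beta|\le6$. The flow is \emph{$a$-flat} with respect to a reference $u$ if it has multiplicity $Q$, if $r|f|+r^2|f_s|\le a$, and if $|z-u(x,t)|\le ar$ on its support.
\end{definition}

We state the two results of this section at unit scale, and use them freely after rescaling. Let $\mathcal S=\{|s|<\frac23,\ |t|<\frac23\}$.

\begin{theorem}[Higher integrability]\label{thm:high}
Let the flow be $a$-flat in $P_1$, with $a\le a_0$. Then:
\begin{enumerate}
\item $\iint_{\mathcal S}(|p|^2+|V|^2)+\nu(\mathcal S)\le Ca^2$, and $|\be_t(\zeta)|\le Ca^2\|\zeta\|_{C^1}$ for all $|t|<\frac23$ and $\zeta\in C^1_c(-\frac23,\frac23)$;
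\item the flow has multiplicity $Q$ in every $P_\rho(Z)\subset P_{1/2}$ with $\rho\ge C\sqrt a$;
\item $\cE(\mathcal S)\le Ca^{9/4}+Ca\sup(|f|+|f_s|)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Smooth approximation]\label{thm:fit}
Let the flow be $a$-flat in $P_1$ with respect to a solution $u$, with $a\le a_0$.
\begin{enumerate}
\item There is a solution $\bar u$ in $P_{1/2}$, the \emph{fit} of $u$, with $\|\bar u-u\|_{C^k}\le C_ka$ for all $k$, which is \emph{balanced}:
\[
\Big|\int\psi(x)\cdot(z-\bar u(x,t))\,d\mu_t\Big|\le Ca^2\|\psi\|_{C^3}\qquad\forall|t|<\tfrac14,\ \psi\in C^3_c(-\tfrac12,\tfrac12).
\]
\item Let $u_1,u_2$ be solutions in $P_{1/2}$, with $u_i-u$ bounded in $C^6$. If $|\int\psi\cdot(u_1-u_2)\,d\mu_t|\le b\|\psi\|_{C^3}$ for the same $t$ and $\psi$, then $\|u_1-u_2\|_{C^k(P_{1/4})}\le C_k(b+a^2)$.
\end{enumerate}
\end{theorem}

In particular, two solutions at distance $O(a)$ from the support differ by $O(a)$, while two balanced solutions differ by $O(a^2)$.

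\subsection{A reverse H\"older inequality on slices}
The next lemma is our version of the key estimate of \cite{HS}.

\begin{lemma}\label{lem:slice}
Let $\mu$ be an integral $1$-varifold in $(-2,2)\times\R^n$, with bounded support, mass at most $M_0$ and curvature $H$. Suppose that $\eps:=\int(|\xi'|^2+|H|)\,d\mu$ is small, depending on $M_0$ and $n$. Then over $(-1,1)$ we have $|\xi'|^2\le C\eps$ a.e., and the crossing number is a.e.\ constant.
\end{lemma}

\begin{proof}
Orient $\xi$ so that $\xi_1\ge0$. Let $q(x)=\sum\theta$ and $\sigma(x)=\sum\theta\xi_1$, the sums running over the crossings at $x$. Testing \eqref{F} with $\zeta(x)e_1$ shows that $\operatorname{osc}\sigma\le\eps$. On any interval $B$ we have
\[
0\le\int_B(q-\sigma)\,dx\le\int_{B\times\R^n}|\xi'|^2d\mu .
\]
Hence there is an integer $q_0\le C$ with $|\sigma-q_0|\le2\eps$, and $q\ge q_0$ a.e. Where $q=q_0$, every crossing has $|\xi'|^2\le4\eps$. Where $q>q_0$, we have $q\le C(q-\sigma)$. On the set $\{\xi_1<\frac12\}$ we have $|\xi'|\le2|\xi'|^2$. Set $b_i(B)=|B|^{-1}\int_{B\times\R^n}|\xi'|^i\,d\mu$. The three observations give
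\[
b_1(B)\le C\sqrt\eps+Cb_2(B).
\]

Let $z_j$ be a vertical coordinate. The varifold over the doubled interval $2B$ is carried by a set whose image under $z_j$ has measure at most $|2B|\,b_1(2B)$. Take an open set $O$ containing this image, with almost the same measure, and smooth functions $0\le\chi\uparrow\mathbf 1_O$. Their primitives $\psi$ are bounded by $|O|$. Test \eqref{F} with $\zeta(x)\psi(z_j)e_j$, where $\zeta$ is a cutoff between $B$ and $2B$. Passing to the limit and summing over $j$, we find
\[
b_2(B)\le Cb_1(2B)\big(b_1(2B)+\eps\big)\le C\big(\eps+b_2(2B)^2\big).
\]
Start from the interval of radius $1$ about any $x\in(-1,1)$ and iterate. This gives $b_2\le C\eps$ at all dyadic scales, so $x_\sharp(|\xi'|^2\mu)\le C\eps\,dx$ on $(-1,1)$. Since $\{\xi_1=0\}$ projects to a null set, it is $\mu$-negligible. Moreover $\sum\theta|\xi'|^2/\xi_1\le C\eps$ a.e. Both conclusions follow.
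\end{proof}

\subsection{Higher integrability: proof of Theorem \ref{thm:high}}
We work on a finite sequence of nested domains, all containing $\mathcal S$. Set $\sigma(s,t)=\sum\theta c$, the density of $s_\sharp(\frac{c^2}g\mu_t)$. By \eqref{inner},
\begin{equation}\label{osc}
\operatorname{osc}_s\sigma\le\int|J|\,d\mu_t .
\end{equation}
At a graphical time this is $O(\delta_0)$, the mean of $\sigma$ is $Q+O(\delta_0)$, and $\sigma\le q\le(1+C\delta_0^2)\sigma$. Hence $q=Q$ a.e., and $0\le\be_t\le Cs_\sharp(|p|^2\mu_t)$.

\smallskip\noindent\emph{Step 1: dissipation.}
By \eqref{B}, \eqref{F} and \eqref{sub}, $\iint|p|^2\le Ca^2$ on $\{|s|<0.95,\ |t|<0.9\}$. Choose graphical times $t_1\in(-0.9,-0.8)$ and $t_2\in(0.8,0.9)$ at which $\int|p|^2d\mu_t\le Ca^2$. Let $\zeta\ge0$ solve $\zeta_t+(v\zeta)_s=0$, with the square of a cutoff as initial datum. Then $|\zeta_s|^2\le C\zeta$. Use \eqref{energy} between $t_1$ and $t_2$, and recall that $|J|\le C|p|(|p|+|V|)$. The terms linear in $V$ can be absorbed, so
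\[
\iint\zeta|V|^2+\int\zeta\,d\nu\le Ca^2 .
\]
Now transport an arbitrary $\zeta$ from time $t$ to time $t_1$ by the same equation. Formula \eqref{energy} gives the bound on $\be_t(\zeta)$, and (1) is proved.

\smallskip\noindent\emph{Step 2: slices.}
Let $D(t)=\int_{|s|<0.9}|V|^2d\mu_t$ and $F(t)=\int_{|s|<0.8}|p|^2d\mu_t$. By \eqref{outer},
\[
F\le C(a^2+a\sqrt D).
\]
We have $\int\zeta(\sigma-Q)\,ds=\be_t(\zeta)-\int\zeta|p|^2g^{-1}d\mu_t$ and $\int(q-\sigma)\,ds\le CF$. Together with \eqref{osc} and (1), this gives on $\{|s|<0.8\}$
\begin{equation}\label{count}
\sup|\sigma-Q|+\int|q-Q|\,ds\le C\big(a^2+F+\sqrt{FD}\big).
\end{equation}
Let $\mathcal B=\{t:D(t)>a\}$, so that $|\mathcal B|\le Ca$. For a.e.\ $t\notin\mathcal B$ we have $\int(|\xi'|^2+|H|)\,d\mu_t\le C\eps_0$ over $\{|s|<0.8\}$. Apply Lemma \ref{lem:slice} on intervals of a fixed small length. It shows that $t$ is graphical over $(-\frac34,\frac34)$; the crossing number is $Q$ by (1). This proves the condition on times in (2), and the mass bound in (2) follows from (1).

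For such $t$ we have $q=Q$, so $|p|^2\le2(Q-\sigma)\le Ca$ by \eqref{count}. These times therefore contribute at most $Ca^{5/2}$ to $\iint_{\mathcal S}|p|^2(|p|+|V|)$, and nothing to $\int_{\mathcal S}|q-Q|$. On $\mathcal B$, the Cauchy--Schwarz inequality gives
\[
\int_{\mathcal B}F\,dt\le Ca^{5/2},\qquad\int_{\mathcal B}\sqrt{FD}\,dt\le Ca^{9/4}.
\]
Since $|p|\le1$, and by \eqref{count}, these bounds control both quantities on $\mathcal B$. The other terms of $\cE$ are estimated by (1).\qed

\subsection{Smooth approximation: proof of Theorem \ref{thm:fit}}
Let $\nabla_s$ be the normal connection. The linearization of the flow at $\gamma$, and its adjoint with respect to $ds\,dt$, act on normal fields by
\[
\cL w=\dot w^\perp-\nabla_s^2w-(\kappa\cdot w)\kappa,\qquad\cL^*\psi=-\dot\psi^\perp-\nabla_s^2\psi-(\kappa\cdot\psi)\kappa+|\kappa|^2\psi .
\]
In a smooth normal frame, $\cL$ is the heat operator plus lower order terms.

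Let $\psi$ be a normal field on $\mathcal S$, compactly supported in $s$. In the next three formulas we omit errors $O(a^2\|\psi\|_{C^2})$, which are bounded by Theorem \ref{thm:high}(1). Use \eqref{B} with $\Phi=\psi\cdot y$, then \eqref{F} with $Y=\psi$, then \eqref{inner} with $w=\nabla_s\psi\cdot y$:
\begin{gather*}
\Big[\int\psi\cdot y\,d\mu_t\Big]=\iint\big(\dot\psi+(\kappa\cdot\psi)\kappa-|\kappa|^2\psi\big)\cdot y+\psi\cdot V,\\
\iint\psi\cdot V=-\iint\nabla_s\psi\cdot p,\qquad-\iint\nabla_s\psi\cdot p=\iint\nabla_s^2\psi\cdot y .
\end{gather*}
Therefore
\begin{equation}\label{lin}
\Big[\int\psi\cdot y\,d\mu_t\Big]=-\iint\cL^*\psi\cdot y+O(a^2\|\psi\|_{C^2}).
\end{equation}

Let $\chi$ equal $1$ on $\{|s|\le0.6,\ t\ge-0.5\}$ and vanish where $|s|\ge0.65$ or $t\le-0.6$. Let $\mathcal G$ be the Dirichlet Green matrix of $\cL$ in $\mathcal S$. Fix $|t|<0.4$ and a normal field $\psi(s)$ supported in $\{|s|<0.58\}$. The field $\phi=\int\mathcal G(s,t;\cdot)^T\psi(s)\,ds$ solves $\cL^*\phi=0$ before time $t$. It equals $\psi$ at time $t$, and $\|\phi\|_{C^2}\le C\|\psi\|_{C^3}$. Applying \eqref{lin} to $\chi\phi$, we get
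\[
\int\psi\cdot y\,d\mu_t=Q\int\psi\cdot w(s,t)\,ds+O(a^2\|\psi\|_{C^3}),
\]
where
\[
w(s,t):=-\frac1Q\iint\big([\cL^*,\chi]\,\mathcal G(s,t;\cdot)^T\big)^Ty .
\]
The commutator is supported away from the pole. Hence $\cL w=0$ and $\|w\|_{C^k}\le C_ka$ on $\{|s|<0.58,\ |t|<0.4\}$. By Theorem \ref{thm:high}(1), it follows that
\begin{equation}\label{bal}
\int\psi\cdot(y-w)\,d\mu_t=O(a^2\|\psi\|_{C^3}).
\end{equation}

The curve $\gamma+w$ has defect $O(a^2)$ in $C^2$. By (P2) there is a solution $\bar u$ within $O(a^2)$ of it, on a neighborhood of $\overline{P}_{1/2}$. By (P1), $\bar u-u=O(a)$ in $C^k$. On the support of the flow,
\[
z-\bar u(x,t)=\Pi(y-w)+O(a^2),\qquad\Pi(y_1,y')=y'-u_xy_1,
\]
with $\Pi$ and $w$ evaluated at the foot point. Replacing $x$ by the foot point in the test function costs another $O(a^2)$. So \eqref{bal} gives (1).

For (2), Theorem \ref{thm:high}(1) implies
\[
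\int\zeta(x)\,d\mu_t=Q\int\zeta\sqrt{1+|u_x|^2}\,dx+O(a\|\zeta\|_{C^1}).
\]
Thus the $(C^3_c)^*$ norm of $u_1-u_2$ is at most $C(b+a\|u_1-u_2\|_{C^1})$ at each time. By (P1), $u_1-u_2=O(b+a)$ in a smaller cylinder. Repeating the argument there gives $O(b+a^2)$.\qed

\section{Tangent cones at good times}\label{ss:cones}

Let $\mathbf D=|H|^2d\mu_t\,dt+\nu$. Call $t_0$ \emph{good} if for every compact $\mathcal K\subset U$ there is $\eps\in(0,\frac12)$ such that
\begin{equation}\label{good}
\mathbf D\big(\mathcal K\times(t_0-r^2,t_0+r^2)\big)\le r^{1+2\eps}\qquad\text{for all small }r .
\end{equation}
For fixed $\mathcal K$ and $\eps$, Vitali's lemma shows that \eqref{good} fails on a set of locally finite $\cH^{1/2+\eps}$ measure. Hence the times that are not good form a set of dimension at most $\frac12$.

\begin{definition}
A point of $\cM$ is \emph{flat} if there are $Q$, $\epsilon\in(0,1)$ and a line $L$ through it with the following property. Take any coordinates centered at the point in which $L$ has slope at most $\eps_0/4$. Then, for all small $r$, the restriction of the flow to the box $\{|x|<r,\ |z|<r\}$ is $r^\epsilon$-flat in $P_r$ with respect to $L$.
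\end{definition}

\begin{theorem}[Tangent cones]\label{thm:cones}
Let $t_0$ be good. At each point of $\spt\mu_{t_0}$ the tangent cone is unique, and it is a stationary integral cone. It is a line at all but countably many points, and whenever it is a line the point is flat.
\end{theorem}

\begin{proof}
Move the point to the origin and let $\mu^r_t$ be the parabolic rescalings. By \eqref{B} and \eqref{good},
\begin{equation}\label{static}
|\mu^r_t(\Phi)-\mu^r_0(\Phi)|\le C_\Phi r^\eps\qquad\text{for bounded }t .
\end{equation}
So every tangent flow is static for all times. Being self-similar, it is a stationary cone made of $2\Theta$ half-lines, counted with multiplicity, where $\Theta=\Theta(0,0)$. In particular $\mu_t(B_\rho)/2\rho\to\Theta$ as $\rho\to0$, uniformly for $|t|\le\rho^2$.

\smallskip\noindent\emph{Step 1: a rate for the density.}
Choose $t\in(-2r^2,-r^2)$ with $\int_{\mathcal K}|H|^2d\mu_t\le Cr^{2\eps-1}$, and put $R=r^{1-\eps}$. Then $\int_{B_{2R}}|H|\,d\mu_t\le Cr^{\eps/2}$. For a.e.\ $\rho$, \eqref{F} gives
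\[
\mu_t(B_\rho)+\int_{B_\rho}X\cdot H\,d\mu_t=\sum_{|X|=\rho}\theta\,|X\cdot\xi| .
\]
We have $\mu_t(B_{2R}\setminus B_R)<(2\Theta+\frac12)R$. By the coarea formula, the spheres $\partial B_{R'}$ crossed at most $2\Theta$ times correspond to a set of $R'\in(R,2R)$ of positive measure. For such a radius, $\mu_t(B_{R'})/R'\le2\Theta+Cr^{\eps/2}$.

The sum above is also at most $\rho\frac d{d\rho}\mu_t(B_\rho)$. Integrating, we obtain $\mu_t(B_\rho)\le2\rho(\Theta+Cr^{\eps/2})$ for all $\rho\le R$. Hence $\int\eta\varrho\,d\mu_t\le\Theta+Cr^{\eps/2}$ for a fixed cutoff $\eta$ equal to $1$ near $0$. By \eqref{Hui},
\[
\iint_{-r^2<t<0}\eta\varrho|S|^2+\int_{-r^2<t<0}\eta\varrho\,d\nu\le Cr^{\eps/2}.
\]

\smallskip\noindent\emph{Step 2: uniqueness.}
Let $\Psi=\psi(X/\sqrt{-t})$ with $\psi\in C^2_c$. Then \eqref{F} gives $\int\varrho\,\Box\Psi\,d\mu_t=\int\varrho\,\nabla\Psi\cdot S\,d\mu_t$. By \eqref{Hui} and Step 1, $\int\Psi\varrho\,d\mu_t$ oscillates by at most $C_\psi r^{\eps/4}$ on $(-r^2,-r^2/4)$. Sum over dyadic scales and use \eqref{static}. We get a single cone $\mathbf C$ such that
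\[
|\mu^r_t(\Phi)-\mathbf C(\Phi)|\le C_\Phi r^{\eps/4}\qquad\text{for bounded }t\text{ and }\Phi\in C_c^2 .
\]

\smallskip\noindent\emph{Step 3: lines.}
Suppose that $\mathbf C$ is a line $L$ with multiplicity $Q$. Take for $\Phi$ a cutoff times $\operatorname{dist}^2(\cdot,L)$. By \eqref{mv}, on bounded sets the rescaled support lies within $Cr^{\eps/8}$ of $L$. By \eqref{sub} and \eqref{good}, the rescaled tilt and curvature tend to $0$ in $L^2$. Lemma \ref{lem:slice} and the convergence of the mass then show that the fraction of graphical times tends to $1$. So the point is flat.

\smallskip\noindent\emph{Step 4: junctions.}
Suppose that other points of the slice with the same density $\Theta$ accumulate at the origin. By upper semicontinuity, $\mathbf C$ has a half-line of multiplicity at least $\Theta$. Stationarity then forces $\mathbf C$ to be a line. Thus every point whose cone is not a line is isolated among the points of its own density. Since $2\Theta\in\mathbb N$, there are countably many such points.
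\end{proof}

For each $Q$, finitely many orientations of the axes suffice to make every line have slope at most $\eps_0/4$. We assign one of them to each flat point. For small $r$ we then define
\[
d(r)=\inf_u\,\sup|z-u(x,t)| .
\]
Here $u$ ranges over the solutions that are references in $P_r$, and the supremum is over the part of $\cM$ above $P_r$ with $|z|<r$. The function $d$ is nondecreasing, and $d(r)\le r^{1+\epsilon}$. The point has \emph{infinite order} if $d(r)=O(r^N)$ for every $N$, and \emph{finite order} otherwise.

We record two observations. First, at each small scale the support stays in the middle of the box. Hence enlarging the vertical side of the box, up to a fixed small size, adds no points above $P_r$. Second, by Theorem \ref{thm:fit}(2), a nearly optimal $u$ differs from $L$ in $P_{r/4}$ by $O(r^\epsilon)$ in every scale invariant $C^k$ norm.

\section{Center manifold and unique continuation}\label{ss:uc}

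\begin{theorem}[Strong unique continuation]\label{thm:uc}
If $(X_0,t_0)$ is a flat point of infinite order, then $X_0$ is a regular point of $\mu_{t_0}$.
\end{theorem}

We place the point at the origin and fix $K=40$. The proof rests on the following two propositions. In both, the quantities of Section \ref{ss:id} are taken with respect to $h$. We identify $(s,t)$ with the corresponding base point; this map is bi-Lipschitz for the parabolic distance. We denote by $\bA$ the image of $|y|^2d\mu_t\,dt$ under $(s,t)$, and by $\bM$ the sum of $\cE$ and the image of $(|y|^2+|p|^2+|V|^2)\,d\mu_t\,dt$.

\begin{proposition}[Center manifold]\label{prop:cm}
On a neighborhood of the origin there are functions $h\in C^8$ and $\lambda\ge0$, with $\lambda(Z)=O(|Z|^N)$ for every $N$, such that for small $r$ and $\eta$:
\begin{enumerate}
\item if $r>\lambda(Z)$, the flow is $Cr^{K-1}$-flat in $P_{2r}(Z)$ with respect to $h$, and there $h$ satisfies \eqref{CSF} up to an error $O(r^{2K-5})$ in $C^2$;
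\item $\lambda(Z)^{2K+3}\le C\bA(P_{5\lambda(Z)}(Z))$;
\item if $\lambda\le\eta$ on $P_{2\eta}(Z)$, then $\cE(P_\eta(Z))\le C\eta^3\bA(P_{7\eta}(Z))$;
\item $\bM(P_r)=O(r^N)$ for every $N$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Propagation of smallness]\label{prop:prop}
Let $\omega$ and $R$ be sufficiently small, with $R\ge2\delta$, where $\delta=\omega^{1/4}$. If $\lambda\le\omega^{100}$ on $\{|s|\le R+\delta,\ |t|\le4\omega\}$, then
\[
\lambda\le\exp(-\omega^{-1/9})\qquad\text{on }\{|s|\le R-2\delta,\ |t|\le\omega/2\}.
\]
\end{proposition}

\subsection{Center manifold: proof of Proposition \ref{prop:cm}}
Fix $r_0$ so small that, for every $r\le10r_0$, the flow is $r^{2K}$-flat in $P_r$ with respect to a solution satisfying the reference bounds with $\eps_0/2$. Let $u_*$ be this solution for $r=10r_0$, and restrict the flow to the corresponding box.

Call $(Z,\rho)$ \emph{admissible} if the flow is $\rho^{K-1}$-flat in $P_\rho(Z)$ with respect to some solution $u^{Z,\rho}$. For $Z\in P_{r_0}$ define
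\begin{gather*}
\lambda(Z)=\inf\{r\le r_0:(Z,\rho)\text{ is admissible for all }\rho\in[r,r_0]\},\\
\ell(Z)=\inf_{Z'}\big(\lambda(Z')+|Z-Z'|\big).
\end{gather*}
Use the solution centered at the origin at scale $4\max\{|Z|,\rho\}$, together with Theorem \ref{thm:high}(2). This shows that $\lambda(Z)\le|Z|^{3/2}$, and that $\lambda(Z)=O(|Z|^N)$ for all $N$. The function $\ell$ is $1$-Lipschitz and $\ell\le\lambda$.

Apply Theorem \ref{thm:fit}(2) at consecutive dyadic scales and sum. For $\lambda(Z)<\rho\le r_0$ and $|\beta|<K$ we get
\begin{equation}\label{room}
|\partial^\beta(u^{Z,\rho}-u_*)|\le Cr_0^{K-|\beta|}\qquad\text{on }P_{\rho/4}(Z).
\end{equation}

From now on, base points and radii are smaller than $r_0/1000$. For $r>\ell(Z)$, choose $Z'$ with $\lambda(Z')+|Z-Z'|<r$, and let $U_{Z,r}$ be the fit of $u^{Z',100r}$. It is defined and balanced on $P_{40r}(Z)$. By \eqref{room} and Theorem \ref{thm:high}(2), the flow is $Cr^{K-1}$-flat with respect to $U_{Z,r}$ in $P_\rho(Z)$, for $r/10\le\rho\le20r$. The reference bounds hold there with $\frac34\eps_0$.

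Balanced solutions at comparable scales agree to second order. Summing over dyadic scales we obtain, for $|\beta|\le10$,
\begin{equation}\label{agree}
|\partial^\beta(U_{Z_1,r'}-U_{Z,r})|\le Cr^{2K-1-|\beta|}\qquad\text{on }P_{2r'}(Z_1),
\end{equation}
whenever $Z_1\in P_{4r}(Z)$ and $\ell(Z_1)<r'\le4r$.

Let $\eps>0$. Take a Whitney partition of unity $(\chi_i)$ subordinate to cylinders $P_{r_i/10}(Z_i)$ of bounded overlap, with $r_i=\ell(Z_i)+\eps$ and $|\partial^\beta\chi_i|\le Cr_i^{-|\beta|}$. Put $h^\eps=\sum\chi_iU_{Z_i,r_i}$. Near a point of $\spt\chi_j$ we write
\[
h^\eps-U_{Z,r}=\sum_i\chi_i(U_{Z_i,r_i}-U_{Z_j,r_j})+(U_{Z_j,r_j}-U_{Z,r})
\]
and apply \eqref{agree} to each term. The resulting bounds are uniform in $\eps$. So a subsequence converges in $C^8$, as $\eps\to0$, to a function $h$ satisfying
\begin{equation}\label{hU}
|\partial^\beta(h-U_{Z,r})|\le Cr^{2K-1-|\beta|}\qquad\text{on }P_{2r}(Z),\quad\text{for }r>\ell(Z),\ |\beta|\le8 .
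\end{equation}
This proves (1), even for $r>\ell(Z)$. For such $r$, Theorem \ref{thm:high} gives after rescaling
\begin{equation}\label{local}
\bM(P_r(Z))\le Cr^{2K-1},\qquad\cE(P_r(Z))\le Cr^{\frac94(K-1)+1}\le Cr^{2K+6}.
\end{equation}
The first bound and a covering by cylinders of radius $r^N$ give (4).

Suppose that $\lambda=\lambda(Z)>0$. Then some $(Z,\rho)$ with $\lambda/2\le\rho\le\lambda$ is not admissible. The solution $U=U_{Z,2\lambda}$ meets every requirement for admissibility except possibly the height bound. Hence $|z-U|>\rho^K$ at some point of the support above $P_\rho(Z)$. By \eqref{mv},
\[
\iint_{P_{4\lambda}(Z)}|z-U|^2\ge\lambda^{2K+3}/C .
\]
By \eqref{hU}, $|h-U|\le C\lambda^{2K-1}$ there, and (2) follows.

Finally, cover $P_\eta(Z)$ by the Whitney cylinders, use \eqref{local} and let $\eps\to0$. This gives
\[
\cE(P_\eta(Z))\le C\int_{P_{2\eta}(Z)}\ell^{2K+3}\,dx\,dt .
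\]
By (2), the integrand is at most $C\bA(P_{7\eta}(Z))$. This proves (3).\qed

\subsection{Carleman estimate: proof of Proposition \ref{prop:prop}}\

\noindent\emph{Step 1: the weight.}
Put $\tau=-t$ and $b=R^2/4\omega$, so that $1\le b\le1/\omega$. Define
\[
\varphi=-\frac{s^2}{4\tau}+b\Big(\log\frac{e\omega}\tau+2\sqrt\tau-2\sqrt\omega\Big),\qquad\Omega=\{0<\tau<3\omega,\ \varphi>0\}.
\]
The set $\Omega$ stays away from $\{\tau=3\omega\}$ and lies in $\{|s|\le R+C\sqrt\omega\}$.

We claim that $\lambda\le C\tau^{10}$ on the $C\tau^{10}$-neighborhood of each point of $\Omega$. For $\tau\ge\omega^{10}$ this is the hypothesis. For $\tau<\omega^{10}$ the points of $\Omega$ satisfy $|Z|\le C\tau^{2/5}$, and the claim follows from $\lambda=O(|Z|^N)$.

Let $\Omega'$ be the union of these neighborhoods. The function $\varphi$ has bounded oscillation on each of them. By Proposition \ref{prop:cm}(3) and (4),
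\begin{equation}\label{absorb}
\int_\Omega\tau^{-6}e^\varphi d\cE\le C\int_{\Omega'}\tau^{24}e^\varphi d\bA,\qquad\int_{\Omega'}\tau^{-6}d\bM\le C\omega^{-60}.
\end{equation}
Moreover $\int_{\Omega'}\tau^{-N}d\bM<\infty$ for every $N$.

\smallskip\noindent\emph{Step 2: the Carleman inequality.}
Set $\zeta=\tau e^\varphi$ and
\[
2\beta:=\dot\varphi+\varphi_s^2+\varphi_{ss}=\tau^{-1}\big(b(1-\sqrt\tau)-\tfrac12-\tfrac12vs\big).
\]
We first compute without cutoffs and without errors. By \eqref{E5}, the sign of $\nu$, and \eqref{E4} tested with $\zeta_s$,
\[
\iint\zeta|V+\varphi_sp|^2\le\iint\big(\tfrac12\dot\zeta-\tfrac12\zeta_{ss}+\zeta\varphi_s^2\big)|p|^2=\iint\zeta\beta|p|^2,
\]
where we used $\varphi_{ss}=-1/2\tau$. By \eqref{E3} tested with $\zeta\beta$, and \eqref{E2} tested with $\zeta\beta_s$,
\[
2\iint\zeta\beta\,y\cdot(V+\varphi_sp)=-2\iint\zeta\beta|p|^2+\iint(\zeta\beta_s)_s|y|^2 .
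\]
By \eqref{Hh},
\[
2\iint\zeta\beta|p|^2=\iint\big((\zeta\beta)^{\textstyle\cdot}+(\zeta\beta)_{ss}\big)|y|^2 .
\]
Expanding the square and combining the three formulas, we find
\[
0\le\iint\zeta|V+\varphi_sp+\beta y|^2\le-\frac12\iint e^\varphi\big((\tau\beta)^{\textstyle\cdot}-\tau\beta_{ss}\big)|y|^2 .
\]
Here $(\tau\beta)^{\textstyle\cdot}-\tau\beta_{ss}=b/(4\sqrt\tau)+O(1)$.

To make this rigorous, multiply each test function by $\chi(\varphi)\mathbf 1_\Omega$, where $\chi$ increases smoothly from $0$ to $1$ on $[0,1]$. A further cutoff near $\tau=0$ can be removed, by the last sentence of Step 1. Three kinds of errors appear.
\begin{itemize}
\item Terms containing a derivative of $\chi$ are supported where $e^\varphi\le e$. By \eqref{absorb} they are $O(\omega^{-60})$.
\item Terms containing $\cE$ are bounded by the first integral in \eqref{absorb}.
\item The lower order errors are at most $C\iint\chi\zeta(|p|^2+(1+|\beta|)|y|^2)$. By \eqref{Hh} tested with $\chi\zeta$, this is at most $Cb\int\chi e^\varphi d\bA$, plus errors of the first two kinds.
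\end{itemize}
The part of $\Omega'$ where $\varphi<1$ contributes $O(\omega^{-60})$. Since $\tau\le3\omega$, everything else is absorbed by $b\int\chi\,\tau^{-1/2}e^\varphi d\bA$. We conclude that
\[
\int_{\Omega\cap\{\varphi\ge1\}}e^\varphi d\bA\le C\omega^{-60}.
\]
If $|\tau-\omega|\le\delta\omega$ and $|s|\le R-\delta$, then
\[
4\tau\varphi\ge R^2(1-C\delta^2)-(R-\delta)^2\ge\tfrac12R\delta\ge\delta^2 .
\]
Therefore
\begin{equation}\label{window}
\bA\big(\{|s|\le R-\delta,\ |t+\omega|\le\delta\omega\}\big)\le\exp(-\omega^{-1/2}/6).
\end{equation}

\smallskip\noindent\emph{Step 3: forward propagation.}
Fix $|s_0|\le R-2\delta$. Let $m=\omega^{-9/16}$, so that $m^2\omega=\omega^{-1/8}$ and $m\delta=\omega^{-5/16}$. The function
\[
\phi=-\sqrt{1+m^2(s-s_0)^2}-4m^2t
\]
satisfies $\dot\phi+\phi_s^2+\phi_{ss}\le-2m^2$. Let $\chi$ be a cutoff equal to $1$ on $\{|s-s_0|\le\delta/4,\ -\omega\le t\le2\omega\}$ and supported in $\{|s-s_0|<\delta/2,\ -\omega(1+\delta/2)<t<3\omega\}$.

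Apply \eqref{Hh} to $\chi e^\phi$ and drop the term with $|p|^2$. Estimate $\cE$ by Proposition \ref{prop:cm}(3) with $\eta=\omega^{100}$. After absorbing, we get
\[
\int\chi e^\phi d\bA\le\omega^{-C}\int_\Sigma e^\phi d\bA,
\]
where $\Sigma$ is the $C\eta$-neighborhood of $\spt\chi$ with $\{\chi=1\}$ removed. On the initial part of $\Sigma$ we have $\phi\le5m^2\omega$, and \eqref{window} applies. On the lateral part $\phi\le5m^2\omega-m\delta/4$. On the final part $\phi\le-8m^2\omega$. On the other hand, $\phi\ge-2-4m^2\omega$ on $\{|s-s_0|\le1/m,\ |t|\le\omega\}$. So this last set has $\bA$-measure at most $\exp(-\omega^{-1/8})$. Proposition \ref{prop:cm}(2) concludes the proof.\qed

\subsection{Unique continuation: proof of Theorem \ref{thm:uc}}
Take $\omega_0$ small and $R_0=\omega_0^{1/5}$. Set $\omega_{j+1}=\omega_j/8$ and $R_{j+1}=R_j-3\omega_j^{1/4}$, so that $R_j\ge R_0/2$ for all $j$. The hypothesis of Proposition \ref{prop:prop} holds for $j=0$, because $\lambda=O(|Z|^N)$. Its conclusion at step $j$ implies its hypothesis at step $j+1$. Hence
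\[
\lambda(s,t)=O(|t|^N)\qquad\text{for every }N,\text{ uniformly in }|s|\le R_0/2 .
\]

At time $0$ we can therefore apply Proposition \ref{prop:cm}(1) and Theorem \ref{thm:high}(1) at all small scales. They show that, near the origin, $\mu_0$ is $Q$ times the length measure on the graph of $h(\cdot,0)$.

It remains to see that $h(\cdot,0)$ is smooth. Let $Z=(x,0)$ be near the origin. On $P_\rho(Z)$, the function $h$ solves \eqref{CSF} up to $O(\rho^N)$ in $C^2$. By (P2) there are solutions $u_\rho$ with $|h-u_\rho|=O(\rho^N)$ on $P_{\rho/2}(Z)$. Apply (P1) to $u_\rho-u_{\rho/2}$ and sum over dyadic scales. Each derivative of $u_\rho$ is then bounded on $P_{\rho/8}(Z)$, uniformly in $\rho$ and $Z$. So on every small interval of length $\rho$, $h(\cdot,0)$ is within $C_N\rho^N$ of a polynomial of degree less than $N$. By Campanato's criterion it is $C^\infty$.\qed

\section{Blow-up argument and proof of Theorem \ref{thm:main}}\label{ss:fin}

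\begin{theorem}\label{thm:fin}
The flat points of finite order form a countable subset of $U\times I$.
\end{theorem}

\subsection{A discrete frequency}
Fix such a point at the origin. Put $r_j=2^{-j}$, $R_j=jr_j$ and $d_j=d(r_j)>0$. Choose an integer $N\ge2$ with $\limsup2^{Nj}d_j=\infty$, and let $M=N+3$. Choose $j_0$ such that flatness holds for $r\le r_{j_0}$, and set
\[
m_j=\max_{j_0\le i\le j}2^{-M(j-i)}d_i\le r_j^{1+\epsilon},\qquad\eps_j=2^{-\epsilon j/8}.
\]
Then $d(\rho)\le C(\rho/r_j)^Mm_j$ for $r_j\le\rho\le r_{j_0}$, and $m_{j+1}\le m_j\le2^Mm_{j+1}$. In what follows $j$ is large, and constants may depend on $M$ and $\epsilon$.

Let $\bar u_r$ be the fit of a nearly optimal solution at scale $4r$. By Theorem \ref{thm:fit}, on $P_r$ it is within $Cd(4r)$ of the support and within $O(r^\epsilon)$ of $L$ in scale invariant norms. For $r/2\le r'\le r$, it differs from $\bar u_{r'}$ on $P_{r'}$ by $O((d(4r)/r)^2)$ in scale invariant norms.

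At step $j$ we use the reference $\bar u_{4R_j}$. Summing the differences between consecutive fits gives
\begin{equation}\label{growth}
|y|\le C(1+|s|/r_j)^Mm_j\qquad\text{for }|s|\le R_j,\ |t|\le100r_j^2 .
\end{equation}
Let $\tau=-t$ and $G=\tau^{-1/2}e^{-s^2/4\tau}$. Let $\chi_j$ be a cutoff between $|s|=R_j/2$ and $|s|=R_j$. For $\alpha\in[0,M]$, put
\begin{gather*}
L(t)=\int\chi_jG|y|^2d\mu_t,\qquad L_j=L(-r_j^2),\qquad Y=2\tau V-sp+\alpha y,\\
\mathcal Y_j(\alpha)=\iint\frac{w}{\tau}\,\chi_jG|Y|^2,\qquad w=(r_j^2/\tau)^{\alpha}\big(\log4-|\log(\tau/r_j^2)|\big)_+ .
\end{gather*}

\begin{lemma}\label{lem:three}
We have
\begin{gather}
L_j\le Cm_j^2,\qquad d_{j+1}^2\le CL_j^{1/2}m_j+C\eps_jm_j^2,\label{two}\\
0\le\mathcal Y_j(\alpha)\le4^\alpha L_{j+1}-2L_j+4^{-\alpha}L_{j-1}+C\eps_jm_j^2 .\label{three}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{growth}. For the second, use \eqref{mv} with $t_1=-r_j^2$ at the points above $P_{r_j/2}$. At time $t_1$ we have $\varrho\le Cr_j^{-1}e^{-s^2/6r_j^2}$, so $\varrho^2/G$ still has Gaussian decay. The Cauchy--Schwarz inequality and \eqref{growth} give the claim.

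For \eqref{three}, we apply Proposition \ref{prop:id} and Theorem \ref{thm:high} after rescaling $P_{4R_j}$ to unit size. The flatness $a$ satisfies both $a\le CR_j^\epsilon$ and $a\le Cj^Mm_j/r_j$. Also $\Lambda+|v|\le CR_j^\epsilon$. Derivatives of the test functions cost powers of $j$, and derivatives of $\chi_j$ come with a factor $e^{-j^2/C}$. So all errors, including the difference between $\dot\zeta$ and $\zeta_t$, are $O(\eps_jm_j^2)$ in the original units. Since consecutive fits agree to second order, the same bound holds for the difference between $L_{j\pm1}$ and $L(-r_{j\pm1}^2)$. We omit these errors below.

Use the variable $\varsigma=-\log\tau$, and set
\[
\mathsf D=2\tau\int\chi_jG|p|^2d\mu_t,\qquad\mathsf W=\int\chi_jG|2\tau V-sp|^2d\mu_t .
\]
Since $G_t+G_{ss}=0$, formula \eqref{Hh} gives $L_\varsigma=-\mathsf D$ in integrated form. Formula \eqref{E3} gives
\[
\int\chi_jG\,y\cdot(2\tau V-sp)\,d\mu_t=-\mathsf D .
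\]
Formulas \eqref{E5} and \eqref{E4}, tested with $4\tau w\chi_jG$ and its $s$-derivative, give $\int w\mathsf W\,d\varsigma\le\int w_\varsigma\mathsf D\,d\varsigma$. Therefore
\[
\mathcal Y_j(\alpha)\le\int\big((w_\varsigma-2\alpha w)\mathsf D+\alpha^2wL\big)d\varsigma=\big\langle(\partial_\varsigma-\alpha)^2w,L\big\rangle .
\]
The distribution $(\partial_\varsigma-\alpha)^2w$ consists of Dirac masses $4^\alpha$, $-2$, $4^{-\alpha}$ at $\tau=r_{j+1}^2$, $r_j^2$, $r_{j-1}^2$. This proves \eqref{three}.
\end{proof}

\begin{lemma}[Convergence of the frequency]\label{lem:freq}
There are $\alpha\in[1+\epsilon,M]$ and $C_*$ such that $m_j^2\le C_*L_j$ for large $j$, and $\mathcal Y_j(\alpha)=o(m_j^2)$.
\end{lemma}

\begin{proof}
Put $n_j=\max\{1,L_{j-1}/L_j\}$ and $\varkappa_j=m_j^2/L_j$. There are arbitrarily large indices $l$ with $2^{Nl}d_l\ge2^{Ni}d_i$ for all $j_0\le i\le l$. For such $l$ we have $m_i\le2^{N(l-i)}d_l$ when $i\le l$. Then \eqref{two} gives
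\[
L_{l-1}\ge d_l^2/C,\qquad L_i\le C4^{N(l-i)}d_l^2 .
\]
Hence the largest $i\le l-1$ with $n_i\le4^{N+1}$ lies within bounded distance of $l$. It satisfies $\varkappa_i\le C_1$, with $C_1$ independent of $l$.

We claim that $n_j\le4^{N+2}$ and $\varkappa_j\le C_*$ for all $j\ge i$, provided that first $C_*$ and then $l$ are chosen large. Assume this up to $j$. Taking $4^\alpha=n_j$ in \eqref{three}, we get $n_jL_{j+1}\ge(1-CC_*\eps_j)L_j$. Thus
\[
n_{j+1}\le(1+CC_*\eps_j)\,n_j .
\]
Since $\sum\eps_j<\infty$, the bound on $n_{j+1}$ follows. Next, $m_{j+1}=\max\{d_{j+1},2^{-M}m_j\}$, so \eqref{two} gives
\[
\varkappa_{j+1}\le\max\big\{C(\varkappa_j^{1/2}+\eps_j\varkappa_j),\ \varkappa_j/4\big\}\le C_* .
\]
This proves the claim.

It follows that $n_j$ converges, say to $4^\alpha$. The bound $L_j\le Cr_j^{2+2\epsilon}$ forces $\alpha\ge1+\epsilon$. In particular $L_{j-1}/L_j\to4^\alpha$, and \eqref{three} gives the last assertion.
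\end{proof}

\subsection{Measure blow-ups at two points: proof of Theorem \ref{thm:fin}}
Suppose that there are uncountably many flat points of finite order. Passing to an uncountable subset, we may assume that they share the orientation of the axes and the parameters $Q$, $\epsilon$, $N$, $j_0$, $C_*$. We may also assume that they share the index from which $m_j^2\le C_*L_j$ holds, and a positive lower bound for $d_{j_0}$.

For each $\eta>0$, uncountably many of these points have exponents within $\eta$ of each other and satisfy $\mathcal Y_j\le\eta m_j^2$ from a common index on. Among them there are arbitrarily close pairs. Letting $\eta\to0$, we obtain a sequence of pairs of distinct points with the following properties. Their base points satisfy $r_j/2<|Z-Z'|\le r_j$, with $j\to\infty$. Both exponents converge to some $\alpha>1$. For both points, $\mathcal Y_i=o(m_i^2)$ when $j-4\le i\le j$. Note that close points of this kind cannot have the same base point, by flatness.

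Primes refer to the second point. We have $d'(r)\le d(4r)$ for $r\ge r_j$, and hence $m_j'\le Cm_j$. By Theorem \ref{thm:fit}(2), the references of the two points at the steps $j-4,\dots,j$ agree to second order. We can therefore express all the fields $Y$ with respect to the reference of the first point at step $j$. The error is $o(m_j)$ in the rescaled $L^2_{\rm loc}$ norm. The set where the orientation of $\xi$ changes is negligible, because there $|p|\ge\frac12$ and Theorem \ref{thm:high}(3) applies.

Center at the first point and rescale parabolically by $r_j$. Divide the rescaled $y$, $p$, $V$ by $m_j/r_j$. By \eqref{growth} and Theorem \ref{thm:high}(1), they are bounded in $L^2_{\rm loc}$ on the strip $\R\times(-64,-4)$. As in \cite{HS}, we take limits only of their products. Along a subsequence, the images under $(s,t)$ of
\[
|y|^2,\quad y\cdot p,\quad|p|^2,\quad p\cdot V,\quad y\cdot V\qquad(\text{times }d\mu_t\,dt)
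\]
converge to measures $\mathsf A,\mathsf B,\mathsf E,\mathsf K,\mathsf J$. The errors in \eqref{E2}--\eqref{E4} vanish in the limit, so
\begin{equation}\label{limit}
\partial_s\mathsf A=2\mathsf B,\qquad\partial_s\mathsf B=\mathsf E+\mathsf J,\qquad\partial_s\mathsf E=2\mathsf K .
\end{equation}
By \eqref{Hh}, $L(t)\ge L_j-o(m_j^2)$ for the times in the strip. Together with Lemma \ref{lem:freq} and the tail bound \eqref{growth}, this shows that $\mathsf A\ne0$.

The second point converges to some $(s_1,t_1)\ne(0,0)$. Both fields $2\tau V-sp+\alpha y$ and $2(\tau+t_1)V-(s-s_1)p+\alpha y$ tend to $0$ in $L^2_{\rm loc}$. Hence so does their difference $2t_1V+s_1p$.

If $t_1=0$, then $p\to0$. So $\mathsf B=\mathsf E=0$, and $\mathsf J=0$ by \eqref{limit}. But then $\alpha\mathsf A=-2\tau\mathsf J=0$, a contradiction.

If $t_1\ne0$, put $b=s_1/2t_1$ and $\vartheta=s+2b\tau$. Then $V+bp\to0$ and $\alpha y-\vartheta p\to0$, so
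\[
\mathsf K=-b\,\mathsf E,\qquad\alpha\mathsf B=\vartheta\,\mathsf E,\qquad\alpha^2\mathsf A=\vartheta^2\,\mathsf E .
\]
The last equation in \eqref{limit} shows that $\mathsf E$ is the product of $e^{-2bs}ds$ with a measure in $t$. The first equation then becomes
\[
\vartheta\,(1-\alpha-b\vartheta)\,\mathsf E=0 .
\]
Since $\alpha\ne1$, for each $t$ the factor in front of $\mathsf E$ vanishes for at most two values of $s$. Thus $\mathsf E=0$ and $\mathsf A=0$, again a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $E$ consist of the times that are not good, the countably many times at which we modified $\mu_t$, and the times of the flat points of finite order. By Section \ref{ss:cones} and Theorem \ref{thm:fin}, $\dim_{\cH}E\le\frac12$.

Let $t\notin E$. Theorem \ref{thm:cones} gives (1). It also shows that a point whose tangent cone is a line is flat. Such a point has infinite order by the choice of $E$, so it is regular by Theorem \ref{thm:uc}. The converse is obvious, and (2) follows. The remaining points are countable by Theorem \ref{thm:cones}, which proves (3).\qed

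\appendix
\section{On regularity in space-time}\label{app}

The following example is a nonlinear version of Tychonoff's solution of the heat equation. It is obtained by solving a sideways Cauchy problem in a Gevrey class.

\begin{proposition}
Let $F\subset\R$ be closed and nowhere dense, possibly of positive measure. There is an integral Brakke flow in $(-\frac12,\frac12)\times\R$ whose support contains $(-\frac12,\frac12)\times\{0\}\times F$, and such that no point of this set has a space-time neighborhood in which the flow is a constant multiple of a smooth embedded flow.
\end{proposition}

\begin{proof}
Consider formal series $\vartheta=\sum_k\vartheta_k(t)x^k/k!$ whose coefficients are smooth and vanish to infinite order on $F$, with finite norm
\[
\|\vartheta\|=\sum_{j,k}\frac{2^{-k}\sup|\vartheta_k^{(j)}|}{(2j+k)!}.
\]
They form a Banach algebra, because $\binom j{j_1}\binom k{k_1}\le\binom{2j+k}{2j_1+k_1}$. Each such series defines a smooth function on $\{|x|<\frac12\}$, analytic in $x$. The operator $\mathcal T\vartheta=\sum\vartheta_k'x^{k+2}/(k+2)!$ has norm at most $\frac14$.

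Summing small Gevrey bumps, we find a function $\phi(t)\ge0$ in this algebra, with zero set $F$ and $\|\phi\|\le\frac14$. The map $\vartheta\mapsto\phi+\mathcal T\tan\vartheta$ is a contraction of the ball of radius $\frac12$. Its fixed point satisfies
\[
\vartheta_{xx}=(\tan\vartheta)_t,\qquad\vartheta(0,t)=\phi(t),\qquad\vartheta_x(0,t)=0 .
\]
Hence $u=\int_0^x\tan\vartheta$ solves \eqref{CSF}. We have $u(\cdot,t)\equiv0$ for $t\in F$. For $t\notin F$, the function $u(\cdot,t)$ is analytic and not identically zero.

The sum of the graph of $u$ and the static $x$-axis is an integral Brakke flow. Along the axis its density equals $2$ when $t\in F$, and equals $1$ off a discrete set when $t\notin F$. Since $F$ is nowhere dense, the claim follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976).
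\bibitem{Alm} F.~J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{Bra} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.
\bibitem{DS} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents II: center manifold}, Ann. of Math. 183 (2016).
\bibitem{Eck} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem{EFV} L. Escauriaza, F.~J. Fern\'andez and S. Vessella, \emph{Doubling properties of caloric functions}, Appl. Anal. 85 (2006).
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T.~M. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478.
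\bibitem{HaS} A. Halavati and L. Spolaor, \emph{Carleman estimates for stationary $Q$-valued maps: a variational approach}, arXiv:2508.14388.
\bibitem{HS} J. Hirsch and L. Spolaor, \emph{Dimension of the singular set for $2$-valued stationary Lipschitz graphs}, arXiv preprint, 2024.
\bibitem{Ilm} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{KaT} K. Kasai and Y. Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations 50 (2014).
\bibitem{KT} L. Kim and Y. Tonegawa, \emph{Existence and regularity theorems of one-dimensional Brakke flows}, arXiv:2004.09763.
\bibitem{KMW} B. Krummel, P. Minter and N. Wickramasekera, \emph{A branch set stratification for stationary varifolds with epsilon-regularity}, arXiv:2606.01511.
\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
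\bibitem{LW} Y.~T. Liu and M. Workman, \emph{Parabolic rectifiability of the Brakke flow}, arXiv:2606.22441.
\bibitem{OA1} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint, 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint, 2026, github.com/openai/math.
\bibitem{Poo} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).
\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{The epsilon-regularity theorem for Brakke flows near triple junctions}, arXiv:2510.02969.
\bibitem{Ton} Y. Tonegawa, \emph{Brakke's mean curvature flow: an introduction}, Springer, 2019.
\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{The blow up method for Brakke flows: networks near triple junctions}, arXiv:1504.01212.
\bibitem{Whi} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
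\end{thebibliography}

\end{document}
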